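\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=black}

\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{exam}[subsection]{Example}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\pic}{Pic}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\oo}{\mathscr O}

\begin{document}
\title{Albanese fibrations on log canonical Calabi-Yau varieties}
\author{Claude}
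\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which pairs occur as generic fibres of log canonical Calabi-Yau pairs over an abelian variety, or over any canonical variety with torsion canonical divisor. The only restriction is that a minimal log canonical centre be locally constant. As a consequence we obtain a birational substitute for the Beauville-Bogomolov decomposition in the log canonical case, together with its converse.
\end{abstract}

\section{Introduction}
By a \emph{log Calabi-Yau pair} we mean a projective log canonical pair $(X,\Delta)$ with $K_X+\Delta\sim_\Q 0$; numerical triviality would give the same class of pairs \cite{go}. When the singularities are Klt, the Albanese morphism of such a pair is described by a theorem of Kawamata and Ambro. We quote it in the form given by Xu.

\begin{thmA}\cite{ka,a,x}
Let $(X,\Delta)$ be a Klt log Calabi-Yau pair over $\C$. Then

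(1) $B=\aut^0(X,\lceil\Delta\rceil)$ is an abelian variety of dimension $h^1(X,\oo_X)$.

(2) The Albanese morphism of $X$ has the form $B\times^G F\to B/G$ for a finite subgroup $G\subset B$.
\end{thmA}

Xu asked what becomes of this for log canonical pairs, and suggested that a semi-abelian variety should take the place of $B$ \cite[Section 5]{x}. Bernasconi, Filipazzi, Patakfalvi and Tsakanikas showed that one part of Theorem A survives, while isotriviality does not.

\begin{thmB}\cite{bfpt}
(1) The Albanese morphism of a log Calabi-Yau pair is a locally stable fibration. If the pair is dlt, every minimal log canonical centre is isotrivial over the Albanese variety.

(2) In each dimension $d\ge 4$ there is a log canonical variety with trivial canonical divisor whose general Albanese fibres are not birational to one another.
\end{thmB}

Part (2) also rules out the Beauville-Bogomolov decomposition, which is known for Klt pairs \cite{mw}. Positive results under further hypotheses can be found in \cite{r,zh}. This leaves open the question of which fibrations actually occur, and hence of what the correct structure theorem is.

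We answer this question. A log Calabi-Yau pair $(F,\Gamma)$ over a function field has a \emph{source} in the sense of Koll\'ar, namely a minimal log canonical centre of a dlt model. The source is a Klt log Calabi-Yau pair, and is often just a point. We show that the conclusion of Theorem A for the source is the \emph{only} condition on $(F,\Gamma)$. Everything else in the fibre may vary in an arbitrary way.

Let $Y$ be a projective variety with canonical singularities and $K_Y\sim_\Q 0$. A source over $\C(Y)$ is called \emph{locally constant over $Y$} if it is crepant birational to the generic fibre of
$$
\widehat Y\times^G (S_0,\Gamma_0)\to Y .
$$
Here $\widehat Y\to Y$ is a finite Galois cover with group $G$, \'etale in codimension one, and $(S_0,\Gamma_0)$ is a finite disjoint union of Klt log Calabi-Yau pairs over $\C$ with an action of $G$ that is transitive on the components. If $Y$ is an abelian variety, so is $\widehat Y$, and we are back at the fibrations of Theorem A.

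\begin{thm}\label{result}
(1) Let $Y$ be as above, and let $(F,\Gamma)$ be a geometrically connected log Calabi-Yau pair over $\C(Y)$. There is a log Calabi-Yau pair $(X,\Delta)$ with a fibration $f\colon X\to Y$ whose generic fibre is $(F,\Gamma)$ if and only if the source of $(F,\Gamma)$ is locally constant over $Y$.

(2) The pair $(X,\Delta)$ in (1) is unique up to crepant birational equivalence over $Y$.

(3) Every log Calabi-Yau pair over $\C$ is crepant birational to a pair as in (1), for a suitable $Y$, with $F$ geometrically rationally connected.
\end{thm}

When $Y$ is abelian and $F$ is geometrically rationally connected, $f$ is the Albanese morphism of $X$. If $\Gamma$ is reduced and $\dim F\ge2$, the boundary can moreover be removed by a crepant birational map (Proposition \ref{nobd}). For instance, every family of cubic hypersurfaces with a marked triangle of lines, parametrized by an open subset of an abelian variety, is birational to the Albanese morphism of a log canonical variety with $K_X\sim_\Q0$ (Example \ref{cubic}).

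The existence statement holds over an arbitrary base (Theorem \ref{ext}). It implies that a family of log Calabi-Yau pairs with constant source extends to a locally stable family over any smooth compactification of its base, with no base change and no blow-up (Corollary \ref{stable}).

For abelian $Y$, the necessity of the condition in (1) is essentially Theorem B (1). The main new point is that the condition is sufficient. Our starting point is an idea of Fujino and Gongyo \cite{fg}, who used Koll\'ar's $\PP^1$-links \cite{k1} to compare the canonical bundle formula of a fibration with that of a minimal log canonical centre. We make this comparison one valuation at a time. We then show that the source also decides whether some divisor over that valuation has log discrepancy at most one. Given such divisors, Birkar's program for very exceptional divisors \cite{bi} contracts all the zeros of the volume form.

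Section 2 fixes the language and lists the results we quote. Section 3 contains the extension theorem. Theorem \ref{result} is proved in Section 4, and Section 5 gives examples.

\section{Preliminaries}
\subsection{Notations}
Varieties are defined over $\C$ unless another field is named. A fibration is a projective surjective morphism of normal varieties with connected fibres. For singularities of pairs we follow \cite{k1}, and for the negative part $N_\sigma=\sum\sigma_P\cdot P$ of a pseudo-effective divisor we follow \cite{n}.

Throughout, $K$ is the function field of a variety, and $(F,\Gamma)$ is a log Calabi-Yau pair over $K$ with $H^0(F,\oo_F)=K$. We write $\C(F)$ for its function field, viewed as an extension of $\C$.

A prime divisor $E$ on a model of $\C(F)$ is \emph{horizontal} if $\ord_E$ is trivial on $K$. Otherwise it is \emph{vertical}. In that case $\ord_E|_K$ is a positive multiple of a normalized divisorial valuation $v$ of $K$ \cite[Lemma 4.1]{bhj}, and we say that $E$ \emph{lies over} $v$. All valuations below are divisorial.

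\subsection{Forms}
A \emph{form} on a function field over $\C$ is a nonzero rational $m$-canonical form $\omega$, with $m>0$ even. We freely replace forms by their powers. For a prime divisor $E$ on a normal model $W$, put
$$
a(E,\omega)=1+\tfrac1m\ord_E\omega,\qquad \Delta_W(\omega)=-\tfrac1m\dv_W\omega .
$$
Then $K_W+\Delta_W(\omega)\sim_\Q0$. The sub-pairs $(W,\Delta_W(\omega))$ are crepant to one another, and $a(E,\omega)$ is their common log discrepancy. If $\widehat E$ extends $E$ to a finite field extension, with ramification index $r$, then
\begin{equation}\label{hurwitz}
a(\widehat E,\omega)=r\cdot a(E,\omega).
\end{equation}

A form $\omega$ on $\C(F)$ \emph{belongs to} $(F,\Gamma)$ if its divisor on $F$ is $-m\Gamma$. Such forms exist, and two of the same weight differ by an element of $K^*$. Let $v$ be a valuation of $K$, and choose $\pi\in K$ with $v(\pi)=1$. We set
$$
c(v,\omega)=\inf\left\{\frac{a(E,\omega)}{\ord_E\pi}\ \Big|\ E\mbox{ lies over }v\right\}.
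$$
This is a log canonical threshold, so it is attained on a log resolution. We call $v$ \emph{visible} for $\omega$ if some $E$ over $v$ has $a(E,\omega)\le1$.

\begin{lem}\label{product}
Let $\tau$ belong to a Klt log Calabi-Yau pair $(S_1,\Gamma_1)$ over $\C$. Let $\nu$ be a form on $K$, and let $v=\ord_P$ and $\pi$ be as above. Then every divisor $E$ over $v$ in the function field of $S_1\times\spec K$ satisfies
$$
a(E,\tau\boxtimes\nu)\ge a(v,\nu)\ord_E\pi ,
$$
with equality exactly for $E=S_1\times P$.
\end{lem}
\begin{proof}
Work on a smooth model $Z$ of $K$, near the generic point of $P$. The difference of the two sides is the log discrepancy of $E$ for $(S_1\times Z,\Gamma_1\times Z+S_1\times P)$. A log resolution of $(S_1,\Gamma_1)$ shows that this pair is plt.
\end{proof}

\subsection{Sources}
Fix a dlt modification of $(F,\Gamma)$ and a minimal log canonical centre $S$ of it; if the pair is Klt, take $S=F$. Adjunction gives a Klt log Calabi-Yau pair $(S,\Gamma_S)$, the \emph{source}. Its crepant birational class over $K$ does not depend on the choices \cite[Theorem 4.45]{k1}. The field $K'=H^0(S,\oo_S)$ is a finite extension of $K$.

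If $\omega$ belongs to $(F,\Gamma)$, its Poincar\'e residue $\omega_S$ belongs to $(S,\Gamma_S)$. For an extension $v'$ of $v$ to $K'$, we define visibility and $c(v',\omega_S)$ using the divisors of $\C(S)$ over $v'$. In the definition of $c(v',\omega_S)$ we keep the same element $\pi\in K$.

Let $Z$ be a normal quasi-projective model of $K$. An \emph{admissible model} is a smooth model $W$ of $\C(F)$, with a fibration $h\colon W\to Z$, such that
\begin{itemize}
\item $h$ factors through a normal projective $Z$-variety with generic fibre $F$;
\item the generic fibre of $h$ is a resolution of the fixed dlt modification which is an isomorphism over the generic point of $S$;
\item $\Delta_W(\omega)$ and all the vertical divisors under consideration together have simple normal crossing support.
\end{itemize}
Any finite set of vertical divisors appears on some admissible model. The closure $S_W$ of $S$ is a component of the intersection of horizontal divisors $D_1,\dots,D_r$ of coefficient one. It lies in no other component of $\Delta_W(\omega)$, and
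\begin{equation}\label{adj}
\Delta_{S_W}(\omega_S)=(\Delta_W(\omega)-D_1-\dots-D_r)|_{S_W}.
\end{equation}

\subsection{Results from birational geometry}\label{tools}
We shall use the following facts.

(a) \cite[Theorem 2.3]{fu}, \cite[Lemma 3.3]{bi}. Consider a $\Q$-factorial dlt pair whose log canonical divisor is relatively pseudo-effective. After finitely many steps of a relative minimal model program (MMP) with ample scaling, this divisor is a limit of relatively movable divisors. If an $\R$-divisor is exceptional for a birational morphism and is such a limit, then it is $\le0$.

(b) \cite[Theorem 3.4]{bi}. Let $(W,\Theta)$ be $\Q$-factorial dlt and $W\to Z$ a fibration. Suppose $K_W+\Theta\sim_{\Q,Z}N$ with $N\ge0$ vertical, and that each prime divisor of $Z$ is dominated by a prime divisor not contained in $\Supp N$. Then an MMP over $Z$ with ample scaling terminates and contracts $N$.

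(c) \cite[Theorem 1.1]{hx}. Let a dlt pair be projective over $Z$, with a good minimal model over a dense open subset of $Z$. If all its log canonical centres dominate $Z$, it has a good minimal model over $Z$.

(d) \cite[Theorems 4.19 and 4.40]{k1}. A log canonical centre $T$ of a dlt pair $(X,\Delta)$ is a dlt pair by adjunction. Its log canonical centres are those of $X$ strictly contained in $T$. Suppose further that $f\colon X\to Z$ is a fibration with $K_X+\Delta\sim_{\Q,Z}0$, and let $s\in Z$. Then the centres which are minimal among those meeting $f^{-1}(s)$ are $\PP^1$-linked. In particular they have the same image in $Z$.

(e) \cite[Theorem 3.6]{fg}, \cite[Theorem 3.3]{a}. Let $\omega$ belong to $(F,\Gamma)$. On a smooth projective model $Z$ of $K$, define the discriminant and the moduli part by
$$
B_Z=\sum_P\big(1-c(\ord_P,\omega)\big)P,\qquad M_Z=-(K_Z+B_Z).
$$
If $Z$ is sufficiently high, then $M_Z$ is nef, and $c(v,\omega)$ is the log discrepancy of $(Z,B_Z)$ at $v$ for every $v$. If moreover $(F,\Gamma)$ is Klt and $M_Z\equiv0$, then over $\overline K$ the pair $(F,\Gamma)$ is isomorphic to a pair defined over $\C$.

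\begin{lem}\label{exc}
Let $\mu\colon W\to X$ be a resolution of a normal projective variety. A pseudo-effective $\mu$-exceptional $\Q$-divisor $D$ satisfies $D=N_\sigma(D)$. In particular it is effective.
\end{lem}
\begin{proof}
Let $H$ be ample on $X$. The divisors $N_\sigma(D)$ and $D-N_\sigma(D)$ are pseudo-effective, and their sum has degree zero against $(\mu^*H)^{\dim X-1}$. Hence $N_\sigma(D)$ is exceptional. Now $D-N_\sigma(D)$ is exceptional and a limit of movable divisors, so it is $\le0$ by \ref{tools} (a). Being pseudo-effective, it vanishes.
\end{proof}

\section{Extending a pair along its source}
In this section $\omega$ is any form belonging to $(F,\Gamma)$. The theorem below is a global kind of inversion of adjunction: a model of the source with effective boundary forces one for the whole pair.

\begin{thm}\label{ext}
Let $Z$ be a normal projective model of $K$, and $D$ a $\Q$-Cartier $\Q$-divisor on $Z$. Assume that $\C(S)$ has a normal projective model $g\colon T\to Z$ on which $\Delta_T(\omega_S)+g^*D$ is effective and defines a Klt pair. Then there is a fibration $f\colon X\to Z$ with generic fibre $F$ such that

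(1) $\Delta:=\Delta_X(\omega)+f^*D$ is effective, and $K_X+\Delta\sim_\Q f^*D$.

(2) $(X,\Delta)$ is log canonical, and all its log canonical centres dominate $Z$.
\end{thm}

The proof rests on two lemmas.

\begin{lem}\label{contract}
Let $h\colon W\to Z$ be an admissible model, and $D$ a $\Q$-Cartier $\Q$-divisor on $Z$. Write
$$
\Delta_W(\omega)+h^*D=\Theta-N
$$
with $\Theta,N$ effective and without common components. Assume that the coefficients of $\Theta$ are at most one, and that each prime divisor of $Z$ is dominated by a prime divisor of $W$ not contained in $\Supp N$.

Then there is a birational contraction $W\dashrightarrow X$ onto a fibration $f\colon X\to Z$, which is an open immersion on $W\setminus\Supp N$, such that $(X,\Delta_X(\omega)+f^*D)$ is a $\Q$-factorial dlt pair with effective boundary. The generic fibre of $f$ maps to $F$ by a birational morphism.
\end{lem}
\begin{proof}
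We have $K_W+\Theta\sim_{\Q,Z}N$. So each step of a $(K_W+\Theta)$-MMP over $Z$ is an isomorphism away from the transform of $N$.

Factor $h$ as $W\to X_0\to Z$, where $X_0$ has generic fibre $F$. Since $\Gamma\ge0$, the horizontal components of $N$ are exceptional over $X_0$. Run an MMP over $X_0$ until $N$ becomes a limit of movable divisors. By \ref{tools} (a), applied over a small open subset of $Z$, no horizontal component of $N$ is left.

Now \ref{tools} (b) applies. An MMP over $Z$ contracts the rest of $N$ without changing the generic fibre. On the resulting model, $\Delta_X(\omega)+f^*D$ is the push-forward of $\Theta$.
\end{proof}

Part (1) of the next lemma is a version of the comparison made in the proof of \cite[Theorem 1.1]{fg}.

\begin{lem}\label{local}
Let $v$ be a valuation of $K$, and let $v'$ be any extension of $v$ to $K'$. Then

(1) $c(v,\omega)=c(v',\omega_S)$.

(2) If this number is nonnegative, $v$ is visible for $\omega$ if and only if $v'$ is visible for $\omega_S$.
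\end{lem}
\begin{proof}
Choose a smooth quasi-projective model $Z$ on which $v=\ord_P$ and $P=\dv\pi$. Let $h\colon W\to Z$ be admissible, with $h^*P$ among the divisors under consideration. We shrink $Z$ around the generic point $s$ of $P$ whenever needed, so that all vertical components of $\Delta_W(\omega)$ and of $h^*P$ dominate $P$. Let $Z'$ be the normalization of $Z$ in $K'$, and let $P'\subset Z'$ be the centre of $v'$.

(1) Put $c=c(v,\omega)$. The coefficients of $\Delta_W(\omega)+c\,h^*P$ are at most one, and some component $E$ of $h^*P$ has coefficient one. Lemma \ref{contract} with $D=cP$ gives a dlt pair $(X,\Delta)$ on which $E$ is still a divisor. The closure $T$ of $S$ is a log canonical centre. Its boundary is $\Delta_T(\omega_S)+c\dv\pi$, and it is log canonical. Hence $c(v',\omega_S)\ge c$.

For equality, we need a log canonical centre of $T$ with image $P'$. Choose a connected \'etale neighbourhood $(Z_1,s_1)\to(Z,s)$ such that the points of $Z'\times_ZZ_1$ over $s_1$ lie on distinct connected components. Let $Z_1'$ be a component whose point over $s_1$ maps to the generic point of $P'$.

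The pull-back $(X_1,\Delta_1)$ of $(X,\Delta)$ to $Z_1$ is dlt, with connected fibres over $Z_1$. It has $T_1=T\times_{Z'}Z_1'$ as a log canonical centre meeting the fibre over $s_1$. A component of the pull-back of $E$ is a log canonical centre with image $\overline{\{s_1\}}$. By \ref{tools} (d), all centres which are minimal among those meeting the fibre over $s_1$ have image $\overline{\{s_1\}}$. One of them lies in $T_1$. The closure of its image in $X$ is a log canonical centre of $T$ with image $P'$.

(2) Suppose that $E$ lies over $v$ and $a(E,\omega)\le1$. We may assume that $E$ is a divisor on $W$. As $c\ge0$, Lemma \ref{contract} applies with $D=0$. On the resulting dlt model, the closure $T$ of $S$ has effective boundary $\Delta_T(\omega_S)$. So any prime divisor $E'\subset T$ dominating $P'$ has $a(E',\omega_S)\le1$.

Conversely, let $E'$ lie over $v'$ with $a(E',\omega_S)\le1$. There is an ideal on $S_W$, cosupported over $P$, whose normalized blow-up extracts $E'$. Principalize its preimage in $\oo_W$ by a log resolution which is an isomorphism over $Z\setminus P$. This gives a new admissible model for which $E'$ is a divisor on $S_W$.

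Let $E$ be a component of $h^*P$ containing $E'$. Since $E'$ has codimension $r+1$ in $W$, the only components of the normal crossing divisor through $E'$ are $D_1,\dots,D_r$ and $E$. By \eqref{adj} we get $a(E,\omega)=a(E',\omega_S)\le1$. Finally, $E$ dominates $P$ because $E'$ does.
\end{proof}

\noindent\emph{Proof of Theorem \ref{ext}.}
Put $a_D(E)=a(E,\omega)-\ord_ED$, and likewise for divisors of $\C(S)$. For a fixed $v$ and a sufficiently divisible weight $m$, the numbers $a_D$ over $v$ are the log discrepancies of $\pi^{-mv(D)}\omega$ and of its residue. So Lemma \ref{local} applies to $a_D$.

Since $T$ is Klt, Lemma \ref{local} (1) gives $a_D(E)>0$ for every vertical $E$. Each prime divisor $P\subset Z$ is dominated by a prime divisor of $T$, and the boundary of $T$ is effective. So Lemma \ref{local} (2) gives a divisor $E_P$ over $\ord_P$ with $a_D(E_P)\le1$. On a given admissible model, all but finitely many $P$ are already dominated by a divisor with $a_D=1$. After extracting $E_P$ for the remaining ones, we can apply Lemma \ref{contract}. We obtain a $\Q$-factorial dlt pair $(X_1,\Delta_1)$ satisfying (1) and (2), whose generic fibre has a birational morphism to $F$.

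It remains to contract the generic fibre to $F$. Let $H\subset X_1$ be the closure of the pull-back of a general very ample divisor on $F$. It contains no log canonical centre, so $(X_1,\Delta_1+\varepsilon H)$ is dlt with the same centres for small rational $\varepsilon>0$. Its log canonical divisor is semiample over a dense open subset of $Z$. By \ref{tools} (c), it has a log canonical model $X$ over $Z$. The generic fibre of $X$ is $F$, and $X_1\dashrightarrow X$ extracts no divisor. Hence $\Delta$ is the push-forward of $\Delta_1$, and is effective. The log discrepancies of $(X,\Delta)$ are again the numbers $a_D$, which gives (2). \qed

\begin{cor}\label{stable}
Let $Z$ be a smooth projective model of $K$. Assume that the source of $(F,\Gamma)$ is crepant birational to $(S_1,\Gamma_1)\times\spec K$, for a Klt log Calabi-Yau pair $(S_1,\Gamma_1)$ over $\C$. Then $(F,\Gamma)$ is the generic fibre of a locally stable family $(X,\Delta)\to Z$ with $K_{X/Z}+\Delta\sim_\Q0$.
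\end{cor}
\begin{proof}
Here $K'=K$, so we can scale $\omega$ to have residue $\tau\boxtimes\nu$, as in Lemma \ref{product}. Apply Theorem \ref{ext} with $T=S_1\times Z$ and $D=\frac1m\dv\nu$.

By Lemmas \ref{product} and \ref{local}, $c(v,\omega)-v(D)$ is the log discrepancy of $Z$ at $v$. This is at least $v(R)$ for every reduced simple normal crossing divisor $R$ on $Z$. So $(X,\Delta+f^*R)$ is log canonical for all such $R$, which implies local stability by \cite[Corollary 4.55]{k2}.
\end{proof}

\section{Proof of the main result}
We begin with the restrictions that a Calabi-Yau total space imposes on the source. Step 1 below follows Zhang's method \cite{z} for non-uniruled quotients.

\begin{prop}\label{rigid}
Let $\omega$ belong to a log Calabi-Yau pair $(X,\Delta)$ over $\C$. Suppose that a dense open subset of $X$ has a fibration over a non-uniruled variety with function field $K$, and let $(F,\Gamma)$ be the generic fibre. Then

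(1) There is a form $\nu$ on $K$ with $a(v,\nu)=c(v,\omega)\ge1$ for all $v$.

(2) There are a finite Galois extension $L/K$ with group $G$, and a faithful action of $G$ on a disjoint union $(S_0,\Gamma_0)$ of Klt log Calabi-Yau pairs over $\C$, such that $(S,\Gamma_S)\cong\spec L\times^G(S_0,\Gamma_0)$.

(3) $L/K$ is unramified at every valuation that is visible for $\omega$.
\end{prop}
\begin{proof}
\emph{Step 1.} Choose smooth projective models with morphisms $\mu\colon W\to X$ and $h\colon W\to Z$, where $Z$ is sufficiently high in the sense of \ref{tools} (e). Only finitely many divisors of $X$ have an image of codimension at least two in $Z$. After extracting the valuations under them, we may assume that there are none.

Let $\Sigma$ be the sum of the prime divisors of $Z$ that are not dominated by a divisor of $X$. It is a finite sum, and $h^*\Sigma$ is $\mu$-exceptional. A prime divisor $P\not\subset\Sigma$ is visible, so $c(\ord_P,\omega)\le1$. Writing $B_Z=B^+-B^-$ with effective divisors having no common component, we see that $B^-$ is supported on $\Sigma$. We have
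$$
h^*K_Z+h^*B^++h^*M_Z=h^*B^-,
$$
and $K_Z$ is pseudo-effective by \cite{bdpp}. Intersect with $(\mu^*H)^{\dim X-1}$, for $H$ ample on $X$. The right-hand side gives zero, hence so does each term on the left.

Since $M_Z$ is nef and $\mu^*H$ is nef and big, it follows that $M_Z\equiv0$. It also follows that $h^*B^+$ is exceptional. Thus $-h^*B_Z\equiv h^*K_Z$ is exceptional and pseudo-effective, and Lemma \ref{exc} gives $B_Z\le0$. As $Z$ is smooth, \ref{tools} (e) shows that $c(v,\omega)\ge1$ for all $v$.

\emph{Step 2.} Let $\rho\colon Z'\to Z$ be any smooth projective model of $K'$ over $Z$, and regard $(S,\Gamma_S)$ as a pair over $K'$. By Lemma \ref{local} (1), its discriminant has coefficient $1-e(v'/v)\,c(v,\omega)$ at $v'$, where $e$ denotes the ramification index. This is the coefficient in the crepant pull-back of $(Z,B_Z)$. So its moduli part is $\rho^*M_Z\equiv0$. By \ref{tools} (e), there is an isomorphism
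$$
\phi\colon(S,\Gamma_S)\times_K\overline K\cong(S_0,\Gamma_0)\times_\C\overline K,
$$
where $S_0$ has one component for each embedding of $K'$ in $\overline K$.

Fix an ample line bundle $\mathscr H$ on $S$. Under $\phi$, it is algebraically equivalent to an ample line bundle $\mathscr H_0$ defined over $\C$. Let $(S_1,\Gamma_1)$ be a component of $(S_0,\Gamma_0)$. The stabilizer of an ample line bundle is a linear algebraic group. So Theorem A (1) shows that
$$
\aut^0(S_1,\lceil\Gamma_1\rceil)\to\pic^0(S_1),\qquad b\mapsto b^*\mathscr H_0\otimes\mathscr H_0^{-1},
$$
is an isogeny, and that the group of automorphisms of $(S_0,\Gamma_0)$ fixing the class of $\mathscr H_0$ is finite.

By the first fact we can arrange that $\phi$ takes $\mathscr H$ to $\mathscr H_0$. The Galois descent cocycle is then a homomorphism from $\mathrm{Gal}(\overline K/K)$ to that finite group. Its image $G$ and the fixed field $L$ of its kernel give (2).

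\emph{Step 3.} Since $S$ is irreducible, $G$ is transitive on the components of $S_0$. Let $G_1$ be the stabilizer of $S_1$. Then $K'=L^{G_1}$, and the function field of $S_1\times\spec L$ is Galois over $\C(S)$ with group $G_1$.

The pull-back of $\omega_S$ has the shape $\tau\boxtimes\widehat\nu$ for a form $\widehat\nu$ on $L$. Let $\widehat v$ be any extension of $v$ to $L$. By Lemma \ref{product}, formula \eqref{hurwitz} and Lemma \ref{local} (1),
\begin{equation}\label{nu}
a(\widehat v,\widehat\nu)=e(\widehat v/v)\,c(v,\omega).
\end{equation}
The right-hand side depends only on $v$. So for $\gamma\in G$ the function $\gamma^*\widehat\nu/\widehat\nu$ has no zeros or poles, and is constant. Hence a power of $\widehat\nu$ is $G$-invariant and comes from a form $\nu$ on $K$. By \eqref{hurwitz} and \eqref{nu}, $a(v,\nu)=c(v,\omega)$. This proves (1).

\emph{Step 4.} Let $v$ be visible. Let $\widehat v=\ord_{\widehat P}$ be an extension to $L$ with inertia group $I\subset G$, and let $v'$ be the valuation of $K'$ under it. By Lemma \ref{local} (2), there is a divisor $E'$ over $v'$ with $a(E',\omega_S)\le1$. Extend it to a divisor $\widehat E$ over $\widehat v$, with ramification index $r$. Then \eqref{hurwitz}, Lemma \ref{product} and \eqref{nu} give
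$$
r\ \ge\ a(\widehat E,\tau\boxtimes\widehat\nu)\ \ge\ c(v,\omega)\ord_{\widehat E}\pi\ \ge\ \ord_{\widehat E}\pi\ \ge\ r .
$$
So equality holds throughout. Hence $\widehat E=S_1\times\widehat P$, and $r=\ord_{\widehat E}\pi=\#I$.

On the other hand, $r$ is the order of the inertia group of $S_1\times\widehat P$ in $G_1$. This group consists of the elements of $I\cap G_1$ acting trivially on $S_1$. Therefore all of $I$ fixes $S_1$ pointwise. The same holds for each conjugate of $I$, since $\widehat v$ was arbitrary. So $I$ acts trivially on $S_0$, and $I=1$ by faithfulness.
\end{proof}

\noindent\emph{Proof of Theorem \ref{result}.}
(1) Suppose that $f\colon(X,\Delta)\to Y$ exists. The variety $Y$ is not uniruled. Every prime divisor of $Y$ is dominated by a divisor of $X$, and is therefore visible. By Proposition \ref{rigid}, the normalization $\widehat Y$ of $Y$ in $L$ is \'etale in codimension one over $Y$. So the source is locally constant.

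Conversely, suppose the source is locally constant, and put $T=\widehat Y\times^GS_0$. The map $\widehat Y\times S_0\to T$ is \'etale in codimension one, so $T$ with its induced boundary is a Klt log Calabi-Yau pair. Let $\theta$ be a form belonging to it. Let $\omega$ be a form of the same weight $m$ belonging to $(F,\Gamma)$. Then $\theta=u\,\omega_S$ for some $u\in K'^*$. We claim that a power of $u$ lies in $K$.

The normalization $Y'$ of $Y$ in $K'$ is a quotient of $\widehat Y$, so it is \'etale over $Y$ in codimension one. Let $v'$ be the valuation of a prime divisor of $Y'$, and $v$ that of its image in $Y$. Lemma \ref{product} gives $c(v',\theta)=1$. By Lemma \ref{local} (1),
$$
v'(u)=m\big(1-c(v,\omega)\big),
$$
which depends only on $v$. So with $d=[K':K]$, the function $u^d/N_{K'/K}(u)$ has no zeros or poles on $Y'$, and is constant. Thus $u^d\in K$.

The form $u^d\omega^d$ belongs to $(F,\Gamma)$ and has residue $\theta^d$. Theorem \ref{ext} with $D=0$ now gives $(X,\Delta)$.

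(2) Let $\omega$ belong to $(X,\Delta)$. For each prime divisor $P\subset Y$, Proposition \ref{rigid} (1) and visibility give
\begin{equation}\label{one}
c(\ord_P,\omega)=1 .
\end{equation}
The forms of two solutions differ by an element of $K^*$. By \eqref{one} it has no zeros or poles on $Y$, so it is constant.

(3) We may assume that $(X,\Delta)$ is dlt; let $\omega$ belong to it. The maximal rationally chain connected quotient is a fibration on a dense open subset of $X$. Its general fibres are rationally connected \cite{hm}, and its base is not uniruled \cite{ghs}. So Proposition \ref{rigid} applies, and we keep the notation of its proof.

The divisor $\frac1m\dv_Z\nu=-B_Z$ is effective and supported on $\Sigma$. For small rational $\varepsilon>0$ the pair $(Z,\varepsilon\Sigma)$ is Klt, and
$$
K_Z+\varepsilon\Sigma\sim_\Q N:=-B_Z+\varepsilon\Sigma .
$$
Let $P$ be a component of $\Sigma$, and let $E\subset W$ be a prime divisor dominating $P$. By Lemma \ref{exc},
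$$
\mult_E(h^*P)\cdot\mult_PN=\sigma_E(h^*N)\le\mult_E(h^*P)\cdot\sigma_P(N).
$$
Hence $N=N_\sigma(N)$, so $(Z,\varepsilon\Sigma)$ has numerical dimension zero. By \cite[Theorem 1.1]{go} it has a minimal model $Z\dashrightarrow Y$, which contracts exactly the components of $N$.

On $Y$ the form $\nu$ has no zeros or poles, and $a(v,\nu)\ge1$ for all $v$. So $Y$ is canonical and $K_Y\sim_\Q0$. Every prime divisor of $Y$ comes from one outside $\Sigma$, and is visible. By Proposition \ref{rigid} the source is locally constant over $Y$.

Part (1) now gives a log Calabi-Yau pair $(X',\Delta')$ over $Y$ with generic fibre $(F,\Gamma)$. Its form $\omega'$ satisfies \eqref{one}. So does $\omega$, because $c(\ord_P,\omega)=a(\ord_P,\nu)=1$. Hence $\omega'/\omega$ is constant, and the two pairs are crepant birational. \qed
\medskip

Finally we remove the boundary. The variety in Theorem B (2) is likewise crepant birational to a plt pair.

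\begin{prop}\label{nobd}
In Theorem \ref{result} (1), assume that $\Gamma$ is reduced and $\dim F\ge2$. Then $(X,\Delta)$ is crepant birational over $Y$ to a log Calabi-Yau pair $(X',0)$ with a fibration $X'\to Y$.
\end{prop}
\begin{proof}
By Proposition \ref{rigid} (1), $\Delta$ has no vertical component. Passing to a dlt modification, we may assume that $X$ is $\Q$-factorial and $\Delta$ is reduced. Choose $k>0$ and a general very ample divisor $H$ such that $k\Delta$ is Cartier and $k(H-\Delta)$ is very ample.

Let $p\colon\widetilde X\to X$ be the normalized blow-up of $\oo_X(-kH)+\oo_X(-k\Delta)$. Its fibres have dimension at most one, so each exceptional divisor dominates a component of $H\cap\Delta$. Over the generic point of such a component, $p$ is the ordinary blow-up of a transversal intersection, and the log discrepancy is one. So the crepant boundary on $\widetilde X$ is the strict transform of $\Delta$.

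Write $p^*(kH)=\widetilde H+E$ and $p^*(k\Delta)=\widetilde\Delta+E$, where $\oo(-E)$ is the pull-back of the ideal. Then $\widetilde H\cap\widetilde\Delta=\emptyset$, and $\widetilde H\sim\widetilde\Delta+p^*k(H-\Delta)$. Hence $|\widetilde H|$ is free, birational, and trivial on $\widetilde\Delta$. Let $\widetilde X\to X'$ be the Stein factorization of the resulting morphism to $\PP^N\times Y$. It contracts the boundary, because $\dim\Delta>\dim Y$.
\end{proof}

\section{Some examples}
Let $A$ be an abelian variety of positive dimension, and put $K=\C(A)$. We start with the log canonical counterpart of the classification in \cite[Example 5.1]{x}.

\begin{exam}
\emph{Non-Klt log Calabi-Yau pairs with one-dimensional Albanese fibres.}

By Proposition \ref{rigid} (1) the generic fibre is not Klt. So $F$ is a conic, and $\lfloor\Gamma\rfloor$ has degree one or two. Theorem \ref{result} lists the crepant birational classes over $A$.

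\smallskip\noindent\emph{Case I.} $\lfloor\Gamma\rfloor$ contains a $K$-point. Then $F=\PP^1_K$, the source is $\spec K$, and $\Gamma=\infty+\Gamma'$. Every effective $\Q$-divisor $\Gamma'$ of degree one on $\mathbf A^1_K$ occurs. For instance, $\Gamma'=\frac13([0]+[1]+[\lambda])$ occurs for any $\lambda\in K$.

\smallskip\noindent\emph{Case II.} $\Gamma$ is a point of degree two. Then
$$
F=\{x^2-\alpha y^2=\beta z^2\},\qquad\Gamma=\{z=0\},\qquad\alpha,\beta\in K^* .
$$
This pair occurs if and only if $K(\sqrt\alpha)$ defines an \'etale double cover of $A$. There is no condition on $\beta$. All the pairs in this case become isomorphic over $\overline K$, so the criterion cannot be read off from the geometric generic fibre.
\end{exam}

\begin{exam}\label{cubic}
\emph{Cubic hypersurfaces.} Let $n\ge2$. Take any quadratic forms $Q_1,\dots,Q_{n-1}$ over $K$ in the variables $x_1,x_2,x_3,y_1,\dots,y_{n-1}$, such that
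$$
F=\Big\{x_1x_2x_3+\sum_jy_jQ_j=0\Big\}\subset\PP^{n+1}_K
$$
is smooth. At each vertex of the triangle $F\cap\{y=0\}$, some $Q_j$ is nonzero. After a general linear change of the $y_j$, all the $Q_j$ are nonzero there. Together with Bertini's theorem, this shows that $y_1=\dots=y_k=0$ is a smooth section of $F$ for $k\le n-2$.

Put $\Gamma=\sum_j\{y_j=0\}$, so that $K_F+\Gamma\sim0$. Away from the triangle, $\Gamma$ has simple normal crossings. Adjunction leads down to a smooth cubic surface with the triangle as its boundary. So $(F,\Gamma)$ is log canonical by inversion of adjunction \cite[Theorem 4.9]{k1}. Its source is a vertex, that is, $\spec K$.

By Theorem \ref{result} and Proposition \ref{nobd}, $F$ is birational to the generic Albanese fibre of a log canonical variety $X$ with $K_X\sim_\Q0$ and Albanese variety $A$.

Every smooth complex cubic of dimension at least two has an equation of this shape. Take $n=3$ and $\dim A=10$. We can then choose the $Q_j$ so that $A$ dominates the ten-dimensional moduli space of cubic threefolds. Thus \emph{a single variety $X$ has the general cubic threefold among its Albanese fibres}, up to birational equivalence. Birational smooth cubic threefolds are isomorphic \cite{cg}. So no dominant base change makes this fibration birational to a product, and no positive-dimensional group of translations lifts to birational maps of $X$.
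\end{exam}

\begin{exam}
\emph{A rational base.} Replace $A$ by $\PP^q$ in Example \ref{cubic}, and give $T=\PP^q$ any Klt Calabi-Yau boundary. By Theorem \ref{ext}, the resulting cubic fibration is birational to a log Calabi-Yau pair, however large the degrees of its coefficients. So the same freedom is present among rationally connected pairs.
\end{exam}

Theorem \ref{result} concerns generic fibres and crepant birational classes. It does not classify rationally connected log Calabi-Yau pairs. Nor does it describe the special fibres, which depend on the choice of the divisors $E_P$ in Theorem \ref{ext}. It would be interesting to know whether there is a canonical choice.

\end{document}
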